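\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem*{conj}{The Critical Set Conjecture}
\newtheorem*{duality}{Schur--Weyl Duality}
\newtheorem*{qfacts}{Facts on Quantum Matrices}
\theoremstyle{definition}
\newtheorem{example}{Example}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\scs}{\operatorname{scs}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ls}{\leqslant}
\newcommand{\gs}{\geqslant}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
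\newcommand{\ce}[1]{\lceil #1\rceil}

\begin{document}

\title{A divisibility theorem and critical sets in Latin squares}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 05B15; Secondary 05A15, 05A30, 05E10, 20C08, 20G42}

\begin{abstract}
Consider a partial Latin square of order $n$ with $s\ls\fl{n^2/4}$ filled
cells. We prove that the number of its completions is a multiple of
$2^{\fl{n^2/4}-s}$. It follows that, for every $n$, the smallest critical set
in a Latin square of order $n$ has exactly $\fl{n^2/4}$ cells, as conjectured
by Nelder, by Mahmoodian, and by Bate and van Rees. It also follows that
$2^{\fl{n^2/4}}$ divides the number of Latin squares of order $n$. The proof
rests on a weighted sum over pairs of permutations which splits into products
of three factors.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{partial Latin square} of order $n$ is an $n\times n$ array, some of
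whose cells are filled from a set of $n$ symbols, with no symbol repeated in a
row or a column. In 1977 Nelder [N] introduced \emph{critical sets}: partial
Latin squares which have exactly one completion to a Latin square, and which
lose this property when any entry is erased. Let $\scs(n)$ be the least number
of filled cells in a critical set of order $n$. Equivalently, $\scs(n)$ is the
least number of entries that can determine a Latin square of order $n$. The
following conjecture was made by Nelder in 1979 (see [HQ]), and independently
by Mahmoodian [M] and by Bate and van Rees [BR].

\begin{conj}
For every positive integer $n$ we have $\scs(n)=\fl{n^2/4}$.
\end{conj}

Critical sets of size $\fl{n^2/4}$ were found by Curran and van Rees [CvR] and
by Cooper, Donovan and Seberry [CDS], so the problem is the lower bound. Bate
and van Rees [BR] proved it for strong critical sets, which can be completed
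one forced cell at a time, and it has been verified for $n\ls8$ (see [Be]).
For general $n$, the early lower bounds were linear (see, e.g., [HAF]). In
2007 Cavenagh [C] obtained a superlinear bound, and Cavenagh and Ramadurai
[CR] later reached the order $n^{3/2}$. The best bound known to us is that of
Hatami and Qian [HQ], who showed that $\scs(n)\gs n^2/10^4$ for all
sufficiently large $n$.

We prove the conjecture by showing that a partial Latin square with too few
entries always has an even number of completions. More precisely, we have the
following result.

\begin{theorem}
If a partial Latin square of order $n$ has $s\ls\fl{n^2/4}$ filled cells, then
the number of its completions is divisible by $2^{\fl{n^2/4}-s}$.
\end{theorem}

\begin{example}
The number $\fl{n^2/4}$ in Theorem 1.1 cannot be increased. We recall the
construction of [CvR] and [CDS]. Put $a=\fl{n/2}$, index the rows and columns
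by $0,\ldots,n-1$, and use the symbols $a,\ldots,a+n-1$. Let $L(i,j)$ be the
symbol congruent to $i+j$ modulo $n$. Erase the set $P$ of cells with
$a\ls i+j\ls a+n-1$. This leaves
\[
\binom{a+1}2+\binom{n-a}2=\fl{n^2/4}
\]
filled cells. In each row and each column, any completion $M$ puts the same
set of symbols into the erased cells as $L$ does. On expanding the square, we
see that
\[
\sum_{(i,j)\in P}(M(i,j)-i-j)^2
\]
does not depend on $M$. It vanishes for $M=L$, so $L$ is the only completion.
\end{example}

\begin{corollary}
The Critical Set Conjecture holds for every $n$.
\end{corollary}

\begin{proof}
By Theorem 1.1, a partial Latin square with fewer than $\fl{n^2/4}$ filled
cells cannot have exactly one completion. Example 1.1 gives
$\scs(n)\ls\fl{n^2/4}$.
\end{proof}

Theorem 1.1 says something even about the empty square. Let $L_n$ be the
number of Latin squares of order $n$, and let $R_n=L_n/(n!(n-1)!)$ be the
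number of reduced ones. Prompted by the large powers of $2$ in the known
values, Alter [A] asked in 1975 for the exponent $\ord_2R_n$ of $2$ in $R_n$.
McKay and Wanless [MW] proved that $\fl{n/2}!$ divides $R_n$, and further
divisors were found by Stones and Wanless [SW]. All earlier lower bounds for
$\ord_2R_n$ of which we are aware are linear in $n$.

\begin{corollary}
For $n\gs2$ we have $2^{\fl{n^2/4}}\mid L_n$ and
\[
\fl{n^2/4}-2n+3\ls\ord_2R_n\ls n^2\log_2n.
\]
\end{corollary}

\begin{proof}
Take $s=0$ in Theorem 1.1, and use $\ord_2(k!)\ls k-1$ for $k\gs1$ together
with $1\ls R_n\ls n^{n^2}$.
\end{proof}

\begin{remark}
Corollary 1.2 determines the growth of $\ord_2R_n$ up to a logarithmic factor.
The exact value asked for by Alter remains unknown.
\end{remark}

Our second theorem does not require an ambient Latin square. Put
$\Omega=\{1,\ldots,n\}$. For subsets $P,Q,R$ of $\Omega^2$, let $C(P,Q,R)$ be
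the number of maps $f\colon P\to\Omega$ for which
\[
(i,j)\mapsto(j,f(i,j))\qquad\text{and}\qquad(i,j)\mapsto(f(i,j),i)
\]
are bijections from $P$ onto $Q$ and $R$ respectively. This is the number of
decompositions into triangles of the tripartite graph whose three bipartite
pieces have edge sets $P$, $Q$ and $R$.

\begin{theorem}
Let $P,Q,R\subseteq\Omega^2$ with $|P|=|Q|=|R|=N\gs\ce{3n^2/4}$. Then
\begin{equation}
C(P,Q,R)\equiv0\pmod{2^{N-\ce{3n^2/4}}}.
\end{equation}
\end{theorem}

\begin{proof}[Deduction of Theorem 1.1]
Let the rows, columns and symbols all be indexed by $\Omega$. Let $P$ be the
set of empty cells, $Q$ the set of pairs $(j,k)$ with the symbol $k$ missing
from column $j$, and $R$ the set of pairs $(k,i)$ with the symbol $k$ missing
from row $i$. Each of these sets has $N=n^2-s$ elements, and $C(P,Q,R)$ is the
number of completions. Finally, $N-\ce{3n^2/4}=\fl{n^2/4}-s$.
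\end{proof}

A partial Latin square \emph{contains a Latin trade} if its filled cells can
be refilled in a different way, keeping the same symbols in every row and
every column.

\begin{corollary}
The largest number of filled cells in a partial Latin square of order $n$
containing no Latin trade is $\ce{3n^2/4}$.
\end{corollary}

\begin{proof}
Let $P,Q,R$ be the sets of row--column, column--symbol and symbol--row pairs
that occur in the partial square. Then $C(P,Q,R)\gs1$. If more than
$\ce{3n^2/4}$ cells are filled, this number is even by Theorem 1.2, so there
is a second filling. The erased entries in Example 1.1 attain the bound.
\end{proof}

Our argument has a parallel in the identity of Sun [Su, Lemma 2.1],
\begin{multline}
\sum_{\sigma,\tau\in S_N}\operatorname{sgn}(\sigma\tau)\prod_{1\ls i<j\ls N}
\bigl(a_jb_{\sigma(j)}c_{\tau(j)}-a_ib_{\sigma(i)}c_{\tau(i)}\bigr)\\
=\prod_{1\ls i<j\ls N}(a_j-a_i)(b_j-b_i)(c_j-c_i),
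\end{multline}
which he used to find Latin transversals (see also [FSX]). Its point is that a
suitably weighted sum over two permutations separates three sets of data into
three factors. We separate $P$, $Q$ and $R$ in a similar way, with weights from
the Hecke algebra in place of signs, and obtain one triple product for each
partition of $N$ with at most $n$ parts. We examine this sum at $q^2=-1$,
where the $q$-analogues of the sign character and the trivial character
coincide. There each of the two summations contributes a zero of order about
$N/2$, while each of the three factors has a pole of order at most $n^2/4$.
This accounts for the threshold $3n^2/4$.

To bound the poles we need tools that do not occur in [Su], namely standard
results on Hecke algebras and quantum matrices. They are stated in Sections 2
and 3. The device of proving divisibility through a cyclotomic factor of a
$q$-analogue is classical.

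We fix some notation. Let $q$ be an indeterminate and $\F=\Q(q)$. For
$z\in\F$, let $\nu(z)$ be the exponent of the irreducible polynomial $q^2+1$
in $z$, with $\nu(0)=\infty$. Then $\cO=\{z\in\F:\nu(z)\gs0\}$ is a discrete
valuation ring containing $\Z[q,q^{-1}]$. We write $y\doteq z$ if
$y=\pm q^ez$ for some $e\in\Z$. Put
\[
[r]=\frac{q^r-q^{-r}}{q-q^{-1}}\qquad\text{and}\qquad[r]!=[1][2]\cdots[r],
\]
with $[0]!=1$. For $r\gs1$ we have
\begin{equation}
\nu([r])=\begin{cases}1&\text{if $r$ is even},\\0&\text{if $r$ is odd},\end{cases}
\qquad\text{and hence}\qquad\nu([r]!)=\fl{r/2}.
\end{equation}
The number of inversions of a permutation $\sigma$ is denoted by
$\ell(\sigma)$. All partitions $\lambda=(\lambda_1\gs\cdots\gs\lambda_n\gs0)$
have at most $n$ nonzero parts. With $\beta_i=\lambda_i+n-i$, we set
\begin{equation}
d_\lambda=\prod_{1\ls i<j\ls n}\frac{[\beta_i-\beta_j]}{[j-i]}.
\end{equation}

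Section 2 contains the $q$-analogue of $C(P,Q,R)$ and its expansion into
triple products. In Section 3 we bound the poles of the Haar functional on
quantum matrices. The two results are combined in Section 4 to prove
Theorem 1.2.

\section{A triple product identity}

Let $V=\F^n$ have basis $e_1,\ldots,e_n$, and let $W=V^{\otimes N}$. The
vectors $e_I=e_{i_1}\otimes\cdots\otimes e_{i_N}$, where
$I=(i_1,\ldots,i_N)\in\Omega^N$, form the \emph{standard basis} of $W$. Let
$E_{IJ}\in\End(W)$ be the corresponding matrix units. The \emph{weight} of $I$
is the vector that records how often each letter occurs in $I$, and $W_\mu$ is
the span of the $e_I$ of weight $\mu$.

For $1\ls r<N$, let $T_r$ act on the tensor factors $r$ and $r+1$ by
\begin{equation}
e_i\otimes e_j\mapsto
\begin{cases}
e_j\otimes e_i&\text{if }i<j,\\
q\,e_i\otimes e_i&\text{if }i=j,\\
e_j\otimes e_i+(q-q^{-1})\,e_i\otimes e_j&\text{if }i>j.
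\end{cases}
\end{equation}
These operators satisfy the braid relations and $(T_r-q)(T_r+q^{-1})=0$, so
they define an action of the Hecke algebra of $S_N$. For $\sigma\in S_N$, let
$T_\sigma$ be the product of the $T_r$ along a reduced word for $\sigma$.
Define
\[
\Phi(X)=\sum_{\sigma\in S_N}T_\sigma XT_{\sigma^{-1}}\qquad(X\in\End(W)).
\]

\begin{lemma}
Let $P,Q,R\subseteq\Omega^2$ have cardinality $N$. There are matrix units
$X,Y,Z$ such that $\tr(X\Phi(Y)\Phi(Z))$ belongs to $\Z[q,q^{-1}]$ and takes
the value $C(P,Q,R)$ at $q=1$.
\end{lemma}

\begin{proof}
Say that a pair of words $(I,J)$ \emph{lists} $P$ if
$P=\{(i_1,j_1),\ldots,(i_N,j_N)\}$. Fix such a pair and put $X=E_{IJ}$. Choose
$Y$ and $Z$ in the same way for $Q$ and $R$. Then
\[
\tr(X\Phi(Y)\Phi(Z))=\sum_{K\in\Omega^N}\Phi(Y)_{JK}\Phi(Z)_{KI},
\]
and this lies in $\Z[q,q^{-1}]$ by (2.1).

At $q=1$ the operator $T_\sigma$ permutes the tensor factors, and $S_N$ acts
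simply transitively on the pairs of words that list $Q$. So $\Phi(Y)_{JK}$
becomes $1$ if $(J,K)$ lists $Q$, and $0$ otherwise. The same holds for $Z$
and $R$. Hence the sum counts the words $K$ such that $(J,K)$ lists $Q$ and
$(K,I)$ lists $R$. The rule $f(i_r,j_r)=k_r$ identifies these words with the
maps counted by $C(P,Q,R)$.
\end{proof}

In the following standard result, the decomposition is due to Jimbo [J] (see
also [KS, \S8.6]). For the Schur relations and the hook formula for the Schur
elements $c_\lambda$, see [GP, \S7.2 and \S10.5].

\begin{duality}
There is a decomposition
\begin{equation}
W=\bigoplus_{|\lambda|=N}V_\lambda\otimes M_\lambda
\end{equation}
in which the Hecke algebra acts only on the second factors, and the
$M_\lambda$ are absolutely irreducible and pairwise nonisomorphic. Each
$V_\lambda$ is a direct sum of weight spaces $(V_\lambda)_\mu$, with
$W_\mu=\bigoplus_\lambda(V_\lambda)_\mu\otimes M_\lambda$. For every linear
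map $G\colon M_\kappa\to M_\lambda$ we have
\begin{equation}
\sum_{\sigma\in S_N}T_\sigma GT_{\sigma^{-1}}=
\begin{cases}c_\lambda\tr(G)\id&\text{if }\kappa=\lambda,\\
0&\text{otherwise},\end{cases}
\end{equation}
where $c_\lambda\in\F$ depends only on $\lambda$ and
\begin{equation}
c_\lambda\doteq\frac{\prod_{i=1}^n[\beta_i]!}{\prod_{1\ls i<j\ls n}[\beta_i-\beta_j]}.
\end{equation}
\end{duality}

For $X\in\End(W)$, define $X^\lambda\in\End(V_\lambda)$ by taking the diagonal
block of $X$ on $V_\lambda\otimes M_\lambda$ and then the partial trace over
$M_\lambda$. Thus
\begin{equation}
\tr\Bigl(X\cdot\bigoplus_\lambda(G_\lambda\otimes\id)\Bigr)
=\sum_\lambda\tr(X^\lambda G_\lambda)
\qquad\text{for all }G_\lambda\in\End(V_\lambda).
\end{equation}
The next lemma is our counterpart of (1.2).

\begin{lemma}
For all $X,Y,Z\in\End(W)$ we have
\begin{equation}
\Phi(X)=\bigoplus_{|\lambda|=N}c_\lambda X^\lambda\otimes\id
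\end{equation}
and
\begin{equation}
\tr(X\Phi(Y)\Phi(Z))=\sum_{|\lambda|=N}c_\lambda^2\,\tr(X^\lambda Y^\lambda Z^\lambda).
\end{equation}
\end{lemma}

\begin{proof}
Every endomorphism of $W$ is a sum of maps $G'\otimes G$ with
$G'\colon V_\kappa\to V_\lambda$ and $G\colon M_\kappa\to M_\lambda$. For such
a map, (2.6) is just (2.3). It follows from (2.6) that
$\Phi(Y)\Phi(Z)=\bigoplus_\lambda c_\lambda^2Y^\lambda Z^\lambda\otimes\id$,
and then (2.5) gives (2.7).
\end{proof}

\section{The quantum determinant and the Haar functional}

Let $A$ be the $\F$-algebra generated by $x_{ij}$ $(i,j\in\Omega)$, subject to
the relations
\begin{equation}
\begin{aligned}
x_{il}x_{ij}&=qx_{ij}x_{il},&\qquad x_{kj}x_{ij}&=qx_{ij}x_{kj},\\
x_{kj}x_{il}&=x_{il}x_{kj},&x_{kl}x_{ij}&=x_{ij}x_{kl}+(q-q^{-1})x_{il}x_{kj}
\end{aligned}
\end{equation}
for $i<k$ and $j<l$. It is a bialgebra with
$\Delta(x_{ij})=\sum_kx_{ik}\otimes x_{kj}$. The relations preserve the degree
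in the variables of each row and of each column, and the word
\emph{homogeneous} will refer to all these $2n$ degrees. Let $A_\cO$ be the
$\cO$-subalgebra generated by the $x_{ij}$. It contains the quantum
determinant
\[
D=\sum_{\sigma\in S_n}(-q)^{-\ell(\sigma)}x_{1\sigma(1)}\cdots x_{n\sigma(n)}.
\]
For $I,J\in\Omega^N$ put $x_{IJ}=x_{i_1j_1}\cdots x_{i_Nj_N}$, and regard the
matrix $\mathbf x=(x_{IJ})$ as an element of $\End(W)\otimes A$.

We use the following known results; see [PW], [NYM] and [KS, Chapters 9 and
11]. Some of these sources write $q^{-1}$ for our $q$. Some work over the
complex numbers, where one may take $q$ transcendental; all the objects below
are defined over $\Q(q)$.

\begin{qfacts}\leavevmode
\begin{enumerate}
\item[(Q1)] The element $D$ is central and is not a zero divisor, and
$A[D^{-1}]$ is a Hopf algebra. Its antipode $\gamma$ is given by the quantum
cofactor formula; in particular, $\gamma(A_\cO)\subseteq A_\cO[D^{-1}]$ and
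$\gamma(D)=D^{-1}$.

\item[(Q2)] With respect to {\rm(2.2)} we have
$\mathbf x=\bigoplus_\lambda u^\lambda\otimes\id$, where
$u^\lambda\in\End(V_\lambda)\otimes A$ is the irreducible corepresentation of
highest weight $\lambda$. For $\lambda=(m^n)=(m,\ldots,m)$, the space
$V_\lambda$ is a line of weight $\lambda$, and $u^\lambda=D^m$.

\item[(Q3)] There is a linear map $h\colon A[D^{-1}]\to\F$, the Haar
functional, with the following orthogonality property. If each
$u^\lambda=(u^\lambda_{rs})$ is written in any basis of weight vectors of
$V_\lambda$, then
\[
h\bigl(u^\kappa_{r's'}\,\gamma(u^\lambda_{sr})\bigr)\doteq
\begin{cases}1/d_\lambda&\text{if }(\kappa,r',s')=(\lambda,r,s),\\
0&\text{otherwise}.\end{cases}
\]
Here $\kappa$ and $\lambda$ may have different sizes.

\item[(Q4)] For $1\ls j<n$ there is a linear functional $\varphi_j$ on $A$
such that the operator $F_j=(\id\otimes\varphi_j)\Delta$ satisfies
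\[
F_j(x_{il})=\delta_{jl}\,x_{i,j+1},\qquad
F_j(fg)=q^{\alpha_j(g)}F_j(f)g+fF_j(g)
\]
for homogeneous $f$ and $g$. Here $\alpha_j(g)$ is the degree of $g$ in column
$j$ minus its degree in column $j+1$.
\end{enumerate}
\end{qfacts}

The $F_j$ are the lowering operators of $U_q(\mathfrak{gl}_n)$. Put
$F_j^{(k)}=F_j^k/[k]!$. By (Q4) and the $q$-binomial theorem, for homogeneous
$f$ and $g$ there are integers $e(0),\ldots,e(k)$ such that
\begin{equation}
F_j^{(k)}(fg)=\sum_{r=0}^kq^{e(r)}F_j^{(r)}(f)\,F_j^{(k-r)}(g).
\end{equation}
For $m\gs1$ and $g\in A$ we write $h_m(g)=h(gD^{-m})$.

\begin{lemma}
{\rm(i)} If $g\in A$ is homogeneous and $h_m(g)\ne0$, then $g$ has degree $m$
in every row and every column.

{\rm(ii)} Let $1\ls j<n$, let $f$ be a product of variables from columns with
index less than $j$, and let $g\in A$ be homogeneous. Then, for any
$i\in\Omega$ and integers $r,k\gs0$,
\begin{equation}
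\frac{[r+k]!}{[r]!\,[k]!}\,h_m\bigl(fx_{ij}^rx_{i,j+1}^k\,g\bigr)
\doteq h_m\bigl(fx_{ij}^{r+k}\,F_j^{(k)}(g)\bigr).
\end{equation}
\end{lemma}

\begin{proof}
By (Q2) the elements $u^\lambda_{rs}$ span $A$, and they are homogeneous
because we use bases of weight vectors. By (Q3), $h_m$ vanishes on all of them
except $u^{(m^n)}=D^m$. This proves (i).

Next we claim that $h_m\circ F_j=0$. We have
$F_j(u^\lambda_{rs})=\sum_pu^\lambda_{rp}\varphi_j(u^\lambda_{ps})$, which is
annihilated by $h_m$ when $\lambda\ne(m^n)$. The remaining element $F_j(D^m)$
is annihilated by (i), since $F_j$ lowers the degree in column $j$. This
proves the claim. Together with (Q4), it gives
$h_m(F_j(f')g)\doteq h_m(f'F_j(g))$ for homogeneous $f'$ and $g$, and so by
iteration
\begin{equation}
h_m\bigl(F_j^{(k)}(f')\,g\bigr)\doteq h_m\bigl(f'\,F_j^{(k)}(g)\bigr).
\end{equation}

From (Q4) and $x_{i,j+1}x_{ij}=qx_{ij}x_{i,j+1}$ we obtain
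\[
F_j(x_{ij}^p)=(1+q^2+\cdots+q^{2p-2})x_{ij}^{p-1}x_{i,j+1}
\doteq[p]\,x_{ij}^{p-1}x_{i,j+1}.
\]
Since $F_j$ annihilates $f$ and $x_{i,j+1}$, it follows that
\[
F_j^{(k)}(fx_{ij}^{r+k})\doteq\frac{[r+k]!}{[r]!\,[k]!}\,fx_{ij}^rx_{i,j+1}^k.
\]
Thus (3.3) is the case $f'=fx_{ij}^{r+k}$ of (3.4).
\end{proof}

\begin{lemma}
If $m$ is a positive even integer, then
$\nu\bigl(h_m(x_{11}^mx_{22}^m\cdots x_{nn}^m)\bigr)=0$.
\end{lemma}

\begin{proof}
We apply Section 2 with $N=mn$. Let $\lambda=(m^n)$, let $I$ be the weakly
increasing word of weight $\lambda$, and put $X=E_{II}$. By (2.5) and (Q2),
\[
x_{11}^m\cdots x_{nn}^m=x_{II}=\tr(X\mathbf x)=\sum_\kappa\tr(X^\kappa u^\kappa).
\]
Here $X^\lambda$ is a scalar and $d_\lambda=1$, so (Q3) gives
$h_m(x_{II})\doteq X^\lambda$.

Let $H\cong(S_m)^n$ be the stabilizer of $I$. Each $\sigma\in S_N$ is uniquely
a product $\rho\tau$, where $\tau\in H$ and $\rho$ is the shortest element of
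$\sigma H$, and then $T_\sigma=T_\rho T_\tau$. By (2.1) we have
$T_\tau e_I=q^{\ell(\tau)}e_I$. Also $T_\rho e_I=e_{\rho I}$, because every
step of a reduced word for $\rho$ exchanges two adjacent letters that are in
strictly increasing order. The matrices $T_r$ are symmetric, so
$T_{\sigma^{-1}}$ is the transpose of $T_\sigma$. Therefore
\[
\Phi(X)=\sum_{\tau\in H}q^{2\ell(\tau)}\sum_\rho E_{\rho I,\rho I}
\doteq([m]!)^n\sum_\rho E_{\rho I,\rho I}.
\]
The last sum is the projection onto $W_\lambda$, and $W_\lambda$ contains
$V_\lambda\otimes M_\lambda$. Comparing with (2.6), we get
$c_\lambda X^\lambda\doteq([m]!)^n$. By (2.4),
$c_\lambda\doteq\prod_{r=0}^{n-1}[m+r]!/[r]!$. As $m$ is even, (1.3) shows
that $c_\lambda$ and $([m]!)^n$ both have valuation $mn/2$. Hence
$\nu(X^\lambda)=0$.
\end{proof}

The following estimate is the heart of the proof. Note that it does not depend
on the degree of $f$.

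\begin{theorem}
For every $f\in A_\cO[D^{-1}]$ we have $\nu(h(f))\gs-\fl{n^2/4}$.
\end{theorem}

\begin{proof}
Choose a positive even integer $m$ with $fD^m\in A_\cO$. For $0\ls i\ls n$,
let $B_i$ be the $\cO$-algebra generated by the variables in rows
$i+1,\ldots,n$, and put
\[
p_i=x_{11}^m\cdots x_{ii}^m,\qquad\cI_i=h_m(p_iB_i),
\]
with $p_0=1$ and $B_n=\cO$. Each $\cI_i$ is an $\cO$-submodule of $\F$. We
have $h(f)\in\cI_0$, and $\cI_n=\cO$ by Lemma 3.2. Since
$\sum_{r=1}^n\fl{r/2}=\fl{n^2/4}$, it is enough to prove that
\begin{equation}
(q^2+1)^{\fl{(n-i+1)/2}}\,\cI_{i-1}\subseteq\cI_i\qquad(1\ls i\ls n).
\end{equation}

The relations (3.1) allow us to move the variables of row $i$ to the left of
those in later rows, and to sort them by column. So $\cI_{i-1}$ is spanned
over $\cO$ by the values
\[
z=h_m\bigl(p_{i-1}\,x_{i1}^{a_1}\cdots x_{in}^{a_n}\,g\bigr)
\]
with $g\in B_i$ homogeneous. Suppose that $z\ne0$. The element $p_{i-1}$
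already has degree $m$ in each of the first $i-1$ columns. Hence Lemma 3.1(i)
forces
\[
a_1=\cdots=a_{i-1}=0\qquad\text{and}\qquad a_i+\cdots+a_n=m.
\]

By (3.2), and because $F_j^{(k)}$ annihilates every generator when $k\gs2$,
each $F_j^{(k)}$ maps homogeneous elements of $B_i$ to homogeneous elements of
$B_i$. Now apply Lemma 3.1(ii) for $j=n-1,n-2,\ldots,i$ in turn. At step $j$
the factor on the left is $p_{i-1}x_{ii}^{a_i}\cdots x_{i,j-1}^{a_{j-1}}$,
which involves only columns with index less than $j$, and we take $r=a_j$ and
$k=a_{j+1}+\cdots+a_n$. The outcome is
\[
\frac{[m]!}{[a_i]!\cdots[a_n]!}\,z\doteq h_m(p_ig')\in\cI_i
\qquad\text{for some }g'\in B_i.
\]
By (1.3), the coefficient of $z$ has valuation
\[
\frac m2-\sum_{j=i}^n\Bigl\lfloor\frac{a_j}2\Bigr\rfloor
=\frac12\,\bigl|\{j:\ i\ls j\ls n,\ a_j\text{ is odd}\}\bigr|.
\]
This integer is at most $\fl{(n-i+1)/2}$, and (3.5) follows.
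\end{proof}

\begin{remark}
Formula (3.3) is a version of the classical straightening relations for Weyl
modules. What we need from it is the count: clearing row $i$ costs a single
$q$-multinomial coefficient with $n-i+1$ parts.
\end{remark}

\section{Proof of Theorem 1.2}

For a partition $\lambda$, let $a(\lambda)$ and $b(\lambda)$ be the numbers of
even and of odd terms among $\beta_1,\ldots,\beta_n$.

\begin{lemma}
Let $|\lambda|=N$. There is a basis of $V_\lambda$ with the following
property. If $X\in\End(W)$ has entries in $\cO$ in the standard basis, then
all entries of $X^\lambda$ have valuation at least $-a(\lambda)b(\lambda)$.
\end{lemma}

\begin{proof}
Fix $0\ne y\in M_\lambda$ and identify $V_\lambda$ with
$V_\lambda\otimes y\subseteq W$. Let $W_\cO$ be the $\cO$-span of the standard
basis. The $\cO$-module $V_\lambda\cap W_\cO$ is the direct sum of its
intersections with the weight spaces, so it has a basis of weight vectors. We
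take this as our basis of $V_\lambda$. The quotient
$W_\cO/(V_\lambda\cap W_\cO)$ is torsion-free, hence free, so our basis
extends to an $\cO$-basis of $W_\cO$. In the extended basis $\mathbf x$ still
has entries in $A_\cO$, and by (Q2) its upper left block is $u^\lambda$. Thus
$u^\lambda_{rs}\in A_\cO$ for all $r$ and $s$.

Put $f=\tr(X\mathbf x)=\sum_{I,J}X_{JI}x_{IJ}\in A_\cO$. Using any bases of
weight vectors for the other $V_\kappa$, we have from (2.5) and (Q2) that
\[
f=\sum_\kappa\sum_{r,s}X^\kappa_{sr}u^\kappa_{rs}.
\]
Therefore (Q3) yields
\[
X^\lambda_{sr}\doteq d_\lambda\,h\bigl(f\,\gamma(u^\lambda_{sr})\bigr).
\]
The argument of $h$ belongs to $A_\cO[D^{-1}]$ by (Q1), so Theorem 3.1 gives
\[
\nu(X^\lambda_{sr})\gs\nu(d_\lambda)-\fl{n^2/4}.
\]
Exactly $a(\lambda)b(\lambda)$ of the differences $\beta_i-\beta_j$ with $i<j$
are odd, and exactly $\fl{n^2/4}$ of the differences $j-i$ are odd. Hence
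$\nu(d_\lambda)=\fl{n^2/4}-a(\lambda)b(\lambda)$ by (1.3) and (1.4), and the
lemma follows.
\end{proof}

\begin{lemma}
If $|\lambda|=N$, then
$2\nu(c_\lambda)-3a(\lambda)b(\lambda)\gs N-\ce{3n^2/4}$.
\end{lemma}

\begin{proof}
Write $a=a(\lambda)$ and $b=b(\lambda)$, so that $a+b=n$. Since
$\sum_i\beta_i=N+\binom n2$, formulas (1.3) and (2.4) give
\[
2\nu(c_\lambda)=2\sum_{i=1}^n\Bigl\lfloor\frac{\beta_i}2\Bigr\rfloor-2\binom a2-2\binom b2
=N+\binom n2-a(a-1)-b^2.
\]
Using $a^2+2ab+b^2=n^2$, we deduce that
\[
2\nu(c_\lambda)-3ab=N-\binom{n+1}2-a(b-1).
\]
The integers $a$ and $b-1$ have sum $n-1$, so $a(b-1)\ls\fl{(n-1)^2/4}$. It
remains to note that
\[
\binom{n+1}2+\Bigl\lfloor\frac{(n-1)^2}4\Bigr\rfloor
=\Bigl\lfloor\frac{3n^2+1}4\Bigr\rfloor=\Bigl\lceil\frac{3n^2}4\Bigr\rceil.
\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem 1.2]
Let $X,Y,Z$ be the matrix units of Lemma 2.1. Put
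\[
G(q)=\tr(X\Phi(Y)\Phi(Z))\in\Z[q,q^{-1}]\qquad\text{and}\qquad k=N-\ce{3n^2/4}\gs0.
\]
For each $\lambda$ with $|\lambda|=N$, compute
$\tr(X^\lambda Y^\lambda Z^\lambda)$ in the basis of Lemma 4.1. With Lemma 4.2
we obtain
\[
\nu\bigl(c_\lambda^2\,\tr(X^\lambda Y^\lambda Z^\lambda)\bigr)
\gs2\nu(c_\lambda)-3a(\lambda)b(\lambda)\gs k.
\]
Hence $\nu(G)\gs k$ by (2.7). Because $q^2+1$ is monic and prime to $q$, we
can write $G(q)=(q^2+1)^kG_1(q)$ with $G_1\in\Z[q,q^{-1}]$. Setting $q=1$ and
using Lemma 2.1, we find that
\[
C(P,Q,R)=G(1)=2^kG_1(1),
\]
which proves (1.1).
\end{proof}

\end{document}
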